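\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,fullpage}

\newcommand{\zed}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\slmf}{\mathfrak{sl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\hmf}{\mathrm{hmf}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\tA}{\tilde{A}}
\newcommand{\oH}{\overline{H}}
\newcommand{\ve}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

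\begin{document}

\title{Equivariant Khovanov-Rozansky Homology and the Tree-width of Concordance Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 57K18, 57K10}

\keywords{Equivariant Khovanov-Rozansky homology, knot concordance, arborescent knot, tree-width}

\begin{abstract}
We prove that there are knots that are not smoothly concordant to any arborescent knot. More generally, for every $k$, the quotient of the concordance group by the knots having a diagram of tree-width at most $k$ has a $\zed^\infty$-summand generated by topologically slice knots.

The proof extends to tangles the exterior algebra action that Wu defined on the $\slmf(N)$ Khovanov-Rozansky homology. With this extension, we show that the equivariant homology of a knot depends only on a jet of the potential, whose order is bounded in terms of the tree-width. For example, the reduced $\slmf(3)$ homology of an arborescent knot is isomorphic to its reduced HOMFLY-PT homology.

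We also answer Wu's question about this action by showing that it is faithful for the $(N,N+1)$ torus knot.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

The purpose of this paper is to show that knots with tree-like diagrams do not exhaust the smooth concordance group. Our tool is the equivariant $\slmf(N)$ Khovanov-Rozansky homology \cite{KR1,Krasner}.

In \cite{Wu}, Wu studied how this homology responds to a deformation of the potential. He found that the first order response is a family of anti-commuting operators $\delta_1,\dots,\delta_{N-1}$ and asked whether they satisfy further relations. We construct such operators for tangles and follow them through the operations that assemble a knot from smaller pieces. If all the pieces have few endpoints, this produces relations that force the $\slmf(N)$ concordance invariants of the knot to be constant from a small $N$ on. We then exhibit twisted torus knots for which these invariants jump at any prescribed $N$.

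The rest of this section gives the background and the statements. Knots and tangles are oriented, concordances are smooth unless we say otherwise, and the ground field is $\C$.

\subsection{Arborescent knots, tree-width and concordance}
Arborescent tangles are those obtained from rational tangles by repeatedly gluing two tangles along discs that contain two endpoints. A knot is \emph{arborescent}, or algebraic in the sense of Conway, if it is a union of two arborescent tangles \cite{BS,Conway}. Two-bridge, pretzel and Montesinos knots are examples. The \emph{tree-width} of a diagram is the tree-width of its underlying $4$-valent graph. Denote by $\mathcal{C}$ the concordance group, by $\mathcal{C}_{\mathrm{arb}}$ the subgroup generated by arborescent knots, and by $\mathcal{C}_k$ the subgroup generated by knots with a diagram of tree-width at most $k$.

For $n\geq 3$, set $r=n\binom{n}{2}+1$, and let $M$ be the least integer with $2M>r(n-1)$. Let $K_n$ be the closure of the $n$-braid
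\begin{equation}\label{def-K-n}
\sigma_1^{-2M}(\sigma_1\sigma_2\cdots\sigma_{n-1})^{r}.
\end{equation}
It is a twisted torus knot. For instance, $K_4$ is the closure of $\sigma_1^{-76}(\sigma_1\sigma_2\sigma_3)^{25}$. The following is our main result.

\begin{theorem}\label{thm-main}
\begin{enumerate}
\item $K_4$ is not concordant to any arborescent knot. In fact, a connected cobordism from the connected sum of $l$ copies of $K_4$ to an arborescent knot has genus at least $l/2$.
\item Every diagram of every knot concordant to $K_n$ has tree-width at least $n/4-1$.
\item Each of the groups $\mathcal{C}/\mathcal{C}_{\mathrm{arb}}$ and $\mathcal{C}/\mathcal{C}_k$, $k\geq 1$, has a $\zed^\infty$-summand generated by topologically slice knots. This remains true after dividing further by all alternating and all quasipositive knots.
\end{enumerate}
\end{theorem}

De Mesmay, Purcell, Schleimer and Sedgwick proved by $3$-dimensional methods that tree-width is unbounded on isotopy classes of knots \cite{DPSS}. Part (2) is a $4$-dimensional strengthening of their theorem. Knot Floer homology shows that knots of bounded bridge number do not generate $\mathcal{C}$ \cite{DHST,JMZ}, but even prime arborescent knots have unbounded bridge number. We know of no earlier proof that $\mathcal{C}_{\mathrm{arb}}\neq\mathcal{C}$. Double branched covers of arborescent knots are graph manifolds, so Part (1) settles the analogue for knots of the question whether graph manifolds generate the homology cobordism group \cite{NST}. Our method says nothing about that question itself.

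\subsection{The tangle width}
An \emph{$m$-tangle}, $m\geq1$, is a tangle diagram in a rectangle with $m$ inputs at the bottom and $m$ outputs at the top. We use four operations:
\begin{itemize}
\item the product $T_1T_2$ of two $m$-tangles, given by stacking;
\item $I$, which adds an upward strand on the right;
\item $\Tr$, which joins the last output to the last input around the right side, provided $m\geq 2$;
\item $\Theta_\tau$, which attaches a pure braid $\tau$ on all $2m$ endpoints, drawn in an annulus around the rectangle.
\end{itemize}

\begin{definition}\label{def-width}
A \emph{construction} of a knot $K$ is an expression in these operations that builds, starting from braids, a $1$-tangle with closure $K$. The \emph{tangle width} $\omega(K)$ is the least $n$ such that $K$ has a construction involving only $m$-tangles with $m\leq n$.
\end{definition}

Both factors of a product may be complicated, so a construction has the shape of a tree. Clearly $\omega(K)\leq n$ if $K$ is a closed $n$-braid. The next lemma is proved in Subsection \ref{subsec-width}.

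\begin{lemma}\label{lemma-width}
If $K$ is arborescent, then $\omega(K)\leq 3$. If $K$ has a diagram of tree-width at most $k$, then $\omega(K)\leq 4k+4$.
\end{lemma}

\subsection{Dependence on the potential}
For $N\geq2$, let $A=\C[b_1,\dots,b_N]$ with $\deg b_i=2N+2-2i$, and put
\[
P(X)=X^{N+1}+b_NX^N+\cdots+b_1X, \qquad \tA=A[x]/(P'(x)), \qquad \deg x=2.
\]
Krasner \cite{Krasner} associates to a diagram $D$ a chain complex $C_P(D)$ of matrix factorizations. We use the conventions of \cite[Section 2]{Wu}. In particular, $\{s\}$ raises the polynomial grading by $s$. For a diagram $D$ of a knot $K$, set
\[
\sC_N(K)=(H(C_P(D),d_{mf}),d_\chi)\{N-1\}.
\]
This is a complex of graded free $\tA$-modules, where $x$ is the variable at a base point, and its homotopy type depends only on $K$. The homology of $\sC_N(K)\otimes_{\tA}\C$ is the reduced $\slmf(N)$ homology $\oH_N(K)$. Up to a shift, the homology of $\sC_N(K)\otimes_A\C$ is the unreduced $\slmf(N)$ homology $H_N(K)$.

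Let $\oH(K)$ be the reduced HOMFLY-PT homology \cite{Kh,KR2}. It is finite dimensional and has three gradings $(i,\alpha,\kappa)$, which are normalized in Subsection \ref{subsec-universal}. Let $c_j$ be a variable of degree $(0,2,-2j)$.

\begin{theorem}\label{thm-jet}
Suppose $\omega(K)\leq n$. Then $U(K)=\oH(K)\otimes\C[c_1,\dots,c_{n-1}]$ carries a $\C[c_1,\dots,c_{n-1}]$-linear differential of degree $(1,0,0)$, vanishing modulo $(c_1,\dots,c_{n-1})$, such that for every $N\geq2$
\[
\sC_N(K)\simeq U(K)\otimes_{\C[c_1,\dots,c_{n-1}]}\tA, \qquad \text{where } c_j\mapsto P^{(j+1)}(x)/j!.
\]
The homological grading on the right is $i$, and the polynomial grading is induced by $\kappa+N\alpha$.
\end{theorem}

\begin{corollary}\label{cor-sl3}
If $N\geq\max\{2,\omega(K)\}$, then $\oH_N(K)$ is isomorphic to $\oH(K)$ with gradings $(i,\kappa+N\alpha)$. In particular, $\oH_3(K)\cong\oH(K)$ for every arborescent knot $K$.
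\end{corollary}

\begin{proof}
For $j<N$, the element $P^{(j+1)}(x)$ has positive degree. So the differential of $U(K)\otimes\tA$ vanishes after tensoring with $\C$.
\end{proof}

Rasmussen proved this isomorphism for sufficiently large $N$ \cite{Ras}. Chandler and Gorsky bounded the required $N$ by the thickness of $\oH(K)$, and deduced that $N=3$ suffices for all knots with at most $10$ crossings and most with $11$ \cite{CG}.

\subsection{The concordance invariants $s_N$}
Make $\C[a]$ an $\tA$-module by sending $b_2$ to $a$, and $x$ and the other $b_i$ to $0$. This corresponds to the potential $X^{N+1}+aX^2$, reduced at the critical point $0$. The homology of $\sC_N(K)\otimes_{\tA}\C[a]$ has rank one. Define $s_N(K)$ by requiring that the generator of this homology modulo torsion have polynomial degree $(2N-2)s_N(K)$.

By the decomposition of graded complexes over $\C[a]$ in \cite[Section 4]{Wu}, this degree is the filtration level of the class surviving the reduced Lee-Gornik spectral sequence. So $s_N$ is the reduced invariant that Lewark and Lobb attach to the polynomial $X^N-X$ and its root $0$.

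\begin{theorem}\cite{Lewark,LL}\label{thm-LL}
Each $s_N$ is a slice-torus invariant. That is, it is a homomorphism on $\mathcal{C}$, its absolute value is at most the slice genus, and it equals the slice genus on positive torus knots. Any two slice-torus invariants agree on alternating knots and on quasipositive knots.
\end{theorem}

Lemma \ref{lemma-criterion} below shows that $s_N$ is integer valued. The following two theorems are proved in Subsection \ref{subsec-jet} and Section \ref{sec-examples}.

\begin{theorem}\label{thm-stable}
$s_N(K)$ is independent of $N$ for $N\geq\max\{2,\omega(K)\}$.
\end{theorem}

\begin{theorem}\label{thm-jump}
With $r$ and $M$ as in \eqref{def-K-n},
\[
s_N(K_n)=\frac{(r-1)(n-1)}{2}-M+\begin{cases}0&\text{if } 2\leq N<n,\\ 1&\text{if } N\geq n.\end{cases}
\]
\end{theorem}

That $s_N(K)$ is eventually constant was observed in \cite{CG}. The first knots whose $\slmf(2)$ and $\slmf(3)$ invariants differ are Lewark's pretzel knots \cite{Lewark}.

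\begin{proof}[Proof of Theorem \ref{thm-main}]
For $n\geq3$, let $\phi_n=s_n-s_{n-1}:\mathcal{C}\to\zed$. By Theorem \ref{thm-stable}, $\phi_n(K)=0$ if $\omega(K)<n$. By Theorem \ref{thm-jump}, $\phi_n(K_n)=1$ and $\phi_n(K_{n'})=0$ for $n'\neq n$. Also, $|\phi_n|$ is at most twice the slice genus. Parts (1) and (2) now follow from Lemma \ref{lemma-width}.

For Part (3), take $n_0=3$ or $n_0=4k+4$. Only finitely many $\phi_n$ are non-zero on a given knot, so we have a homomorphism $(\phi_n)_{n>n_0}:\mathcal{C}\to\bigoplus_{n>n_0}\zed$. It vanishes on $\mathcal{C}_{\mathrm{arb}}$ or $\mathcal{C}_k$, respectively, and on alternating and quasipositive knots. Borodzik and Feller proved that every knot is topologically concordant to a strongly quasipositive knot \cite{BF}. Choose such a knot $J_n$ for $K_n$. The knots $K_n\#(-J_n)$, $n>n_0$, are topologically slice and map to the standard basis. So they span a direct summand of the quotient.
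\end{proof}

\subsection{Wu's exterior algebra action}
Wu's operator $\delta_i$ on $H_N(K)$ is the first differential associated to the potential $X^{N+1}+b_iX^i$. He proved that $\delta_N=0$ and that $\delta_1,\dots,\delta_{N-1}$ generate an action of $\bigwedge^\ast\C^{N-1}$. He then asked whether this action factors through a proper quotient \cite[Subsection 1.6]{Wu}. It does not in general, but it does on knots of small tangle width. Denote by $\Delta$ the positive half twist.

\begin{theorem}\label{thm-action}
Let $N\geq n\geq 2$.
\begin{enumerate}
\item If $\omega(K)\leq n$, then every product of $n$ of the operators $\delta_i$ vanishes on $H_N(K)$.
\item If the knot $K$ is the closure of $\Delta^2\gamma$ for a positive $n$-braid $\gamma$, then $\delta_1\cdots\delta_{n-1}\neq0$ on $H_N(K)$.
\end{enumerate}
In particular, $\bigwedge^\ast\C^{N-1}$ acts faithfully on the $\slmf(N)$ homology of the $(N,N+1)$ torus knot.
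\end{theorem}

For $(n,n+1)$ torus knots, the related action of Rasmussen's differentials on $\oH$ was computed by Gorsky and Mellit \cite{GM}.

\subsection{Organization of this paper}
Section \ref{sec-soergel} describes the complexes of tangles in terms of Soergel bimodules. Section \ref{sec-operators} constructs the operators on tangles. Theorems \ref{thm-jet} and \ref{thm-stable} are proved in Section \ref{sec-jet}, Theorem \ref{thm-jump} in Section \ref{sec-examples}, and Theorem \ref{thm-action} in Section \ref{sec-action}. Some familiarity with \cite{KR1} or \cite[Section 2]{Wu} will be helpful.

\section{Tangles and Soergel Bimodules}\label{sec-soergel}

The relation between Soergel bimodules and Khovanov-Rozansky matrix factorizations goes back to \cite{Becker,Kh,Ras,Webster}. We need it at the level of morphisms and over $A$, so we include proofs. In Subsection \ref{subsec-Q} we also allow $N=1$. Throughout, $\Hom$ is the direct sum of the spaces of homogeneous morphisms of all polynomial degrees, and $K^b$ is the bounded homotopy category.

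\subsection{Soergel bimodules}
Let $R=\C[x_1,\dots,x_m]$ and $R^e=R[y_1,\dots,y_m]$, with all variables of degree $2$. We regard $R$-bimodules as $R^e$-modules. The $x_i$ belong to outputs and the $y_i$ to inputs. Let $B_i=R\otimes_{R^{(i,i+1)}}R$. Tensor products of the $B_i$ are \emph{Bott-Samelson bimodules}, and those with at least one factor are called \emph{non-trivial}. The category $\cS_m$ of Soergel bimodules consists of direct sums of shifted summands of Bott-Samelson bimodules. Its objects are annihilated by the ideal $\fI\subset R^e$ generated by the differences $e_k(x)-e_k(y)$ of elementary symmetric polynomials.

The Rouquier complex $F(\beta)$ of a braid word is the tensor product of the complexes
\[
F(\sigma_i)=[B_i\xrightarrow{1\mapsto1}R],\qquad F(\sigma_i^{-1})=[R\xrightarrow{1\mapsto y_i-x_{i+1}}B_i\{-2\}],
\]
where $R$ is at homological degree $0$. We use the following known facts.
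\begin{itemize}
\item[(S1)] \cite{Soergel92} Up to shift, the indecomposable objects $B_v$ of $\cS_m$ are indexed by permutations $v$, and $B_v$ is a summand of the Bott-Samelson bimodule of any reduced word for $v$. The longest permutation gives $B_{\mathrm{top}}=R^e/\fI$. The product of $B_{\mathrm{top}}$ with a Soergel bimodule, on either side, is a sum of shifts of $B_{\mathrm{top}}$.
\item[(S2)] \cite{BGS,Soergel90,Soergel92} Let $\mathbf{B}=\bigoplus_vB_v$, with each $B_v$ shifted to be self-dual. The algebra $\End(\mathbf{B})$ is non-negatively graded, and its quotient by $(x_1,\dots,x_m)$ is Koszul. Hence $\End(\mathbf{B})$ is generated by the $x_i$ and elements of degrees $0$ and $1$.
\item[(S3)] For $B,B'\in\cS_m$, the module $\Ext^e_{R^e}(B,B')$ is finitely generated and free over $R$, and vanishes for $e>m$. Indeed, tensoring with $B_i$ is self-adjoint up to shift, so we may take $B=R$. That case is \cite[Proposition 4.6]{Ras}; see also \cite{WW}.
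\item[(S4)] \cite{Rouquier} The homotopy type of $F(\beta)$ depends only on the braid. By \cite[Theorem 6.9]{EW}, $F(\Delta)$ is homotopy equivalent to a complex in degrees $-\binom m2,\dots,0$ whose lowest term is a shift of $B_{\mathrm{top}}$.
\end{itemize}

\subsection{The category $\cQ_m$}\label{subsec-Q}
Let $S=A\otimes R^e$ and $W=\sum_i(P(x_i)-P(y_i))\in\fI S$. For $B,B'\in\cS_m$, write
\[
E^e(B,B')=A\otimes\Ext^e_{R^e}(B,B')=\Ext^e_S(A\otimes B,A\otimes B').
\]
Given $u\in\fI S$, choose a null-homotopy $s_u$ of multiplication by $u$ on a free resolution of $A\otimes B$. Precomposition with $s_u$ induces $\iota_u:E^e\to E^{e-1}$. Since negative Ext groups vanish, $\iota_u$ is independent of the choices and $\iota_u^2=0$. The operator $\iota_u$ is $S$-linear in $u$. In particular,
\begin{equation}\label{eq-I2}
\iota_u=0\quad\text{for } u\in\fI^2S.
\end{equation}

\begin{lemma}\label{lemma-acyclic}
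The homology of $(E^\ast(B,B'),\iota_W)$ is concentrated in degree $e=0$.
\end{lemma}

\begin{proof}
Take a resolution with differential $d$ by free modules of finite rank, and differentiate the matrix identity $ds_W+s_Wd=W$ with respect to $x_i$. This shows that $\partial d/\partial x_i$ induces a null-homotopy of $P'(x_i)$ on $(E^\ast,\iota_W)$. By (S3), we have a complex of length $m$ of finitely generated free $A[x_1,\dots,x_m]$-modules. Its homology is annihilated by the regular sequence $P'(x_1),\dots,P'(x_m)$. The acyclicity lemma of Peskine and Szpiro \cite[Section 1.4]{BH} gives the result.
\end{proof}

Denote by $\hmf_m$ the idempotent completed homotopy category of graded matrix factorizations of $W$ over $S$. Let $A\otimes\cS_m$ have the objects of $\cS_m$ and the morphism spaces $E^0(B,B')$.

\begin{proposition}\label{prop-functor}
There is a full $A$-linear graded functor $A\otimes\cS_m\to\hmf_m$ whose kernel is $\iota_WE^1$. It is compatible with products and with $I$. There are no non-zero morphisms of odd $\zed_2$-degree between objects in its image. For $N\geq2$ and a braid $\beta$ of writhe $w$, it takes $F(\beta)\{(N-1)w\}$ to $C_P(\beta)$.
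\end{proposition}

\begin{proof}
A Bott-Samelson bimodule $B$ corresponds to a stack of wide edges. Let $C_B$ be the Koszul matrix factorization of this graph, shifted so that its generator of exterior degree $0$ has polynomial degree $0$. Its differential is $d_++d_-$, where $d_+$ lowers the exterior degree and $d_-$ raises it. The entries of $d_+$ form a regular sequence defining $B$. So $(C_B,d_+)$ is a free $S$-resolution $\pi:C_B\to A\otimes B$ of finite length, and $d_-$ is a choice of $s_W$.

For any matrix factorization $G$ of $W$, the map $\pi_\ast:\Hom_S(G,C_B)\to\Hom_S(G,A\otimes B)$ is a quasi-isomorphism. Indeed, its cone has a finite filtration by exterior degree, whose associated graded complex is exact. So a morphism $f\in E^0(B,B')$ determines a unique homotopy class $\tilde f:C_B\to C_{B'}$ with $\pi\tilde f\simeq f\pi$. The maps $\pi$ are compatible with stacking and with adding a strand. By uniqueness, $f\mapsto\tilde f$ is a functor compatible with both operations. It extends to summands.

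Now filter $\Hom_S(C_B,A\otimes B')$ by exterior degree. The homology with respect to $d_+$ is $E^\ast(B,B')$, and the next differential is $\iota_W$. By Lemma \ref{lemma-acyclic}, the total homology is $E^0/\iota_WE^1$, and it has even degree. Finally, the maps $\chi_0$ and $\chi_1$ defining $C_P(\sigma_i^{\mp1})$ lift the two bimodule maps in $F(\sigma_i^{\mp1})$, as their matrices in \cite[Section 2]{Wu} show.
\end{proof}

Let $\cQ_m$ be the category with the objects of $\cS_m$ and the morphism spaces $E^0/\iota_WE^1$. We identify it with a full subcategory of $\hmf_m$. By (S1) and (S2), each object is a finite sum of objects whose degree $0$ endomorphisms are scalars. So $\cQ_m$ is closed under summands. As there are no odd morphisms, shifts of the $\zed_2$-grading play no role, and we suppress them. Note that
\[
\End_{\cQ_m}(R)=A[x_1,\dots,x_m]/(P'(x_1),\dots,P'(x_m)).
\]
In particular, $\cQ_1$ is the category of finitely generated graded free $\tA$-modules.

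\subsection{Arbitrary tangles}
The complex $C_P(T)$ of a tangle diagram is a tensor product of local pieces. We use two of its standard properties.
\begin{itemize}
\item Reidemeister moves induce local homotopy equivalences \cite{Krasner,Wu-equi}.
\item Multiplications by two variables on the same strand are homotopic. Across a crossing, the homotopy is, up to a scalar, the $\chi$-map in the direction opposite to the differential.
\end{itemize}

On matrix factorizations, $I$ is the tensor product with the factorization $L$ of an arc. Up to shift, $\Tr$ is the tensor product over $A[x_m,y_m]$ with the dual of $L$. So there is a natural isomorphism
\begin{equation}\label{eq-adj}
\Psi:\Hom_{\hmf_{m-1}}(G,\Tr\, G')\xrightarrow{\cong}\Hom_{\hmf_m}(IG,G')\{1-N\},
\end{equation}
which commutes with multiplication by $x_m$.

\begin{lemma}\label{lemma-all-graphs}
$\Tr$ takes $\cQ_m$ to $\cQ_{m-1}$. The matrix factorization of any MOY graph with $m$ inputs at the bottom and $m$ outputs at the top belongs to $\cQ_m$.
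\end{lemma}

\begin{proof}
Every permutation has a reduced word in which the transposition $(m-1,m)$ occurs at most once. Applying $\Tr$ to the corresponding graph produces either a disjoint circle or a loop on a wide edge. Removing it gives $N$ or $N-1$ shifted copies of a stack of wide edges on $m-1$ strands \cite{Krasner}. By (S1), this proves the first statement.

By Alexander's theorem for tangles, every $m$-tangle is isotopic to $\Tr^l(\beta)$ for some braid $\beta$. So its complex is homotopy equivalent to a bounded complex over $\cQ_m$. The complex of a crossing is a cone on a map between a wide edge and two parallel arcs. By induction on the number of wide edges, the same conclusion holds for diagrams with both crossings and wide edges. In particular, the factorization of a MOY graph is homotopy equivalent to a complex over $\cQ_m$. It is then a summand of the degree $0$ term of that complex.
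\end{proof}

If the $1$-tangle $T$ has closure $K$, then $\sC_N(K)$ is $C_P(T)$, viewed as a complex over $\cQ_1$. For an $m$-braid word $\beta$ of writhe $w$, put
\[
\sC_N(\beta)=\Hom_{\cQ_m}(R,F(\beta)),\qquad \ell(\beta)=w-m+1.
\]
This is a complex of $\tA$-modules with $x=x_1$. If $\beta$ has closure $K$, then \eqref{eq-adj} gives
\begin{equation}\label{eq-braid}
\sC_N(K)\simeq\sC_N(\beta)\{(N-1)\ell(\beta)\}.
\end{equation}
The definition of $\sC_N(\beta)$ also makes sense for $N=1$. In that case the factorization of a wide edge has an invertible entry and is contractible. So $\sC_1(\beta)=\tA=\C[x]$.

\section{Operators on Tangles}\label{sec-operators}

Wu's operators are obtained by differentiating the differential with respect to the coefficients of $P$. For a tangle this is not possible in every direction, since the relations in $\cQ_m$ involve $P$. It is possible when the variation of $P'$ vanishes at the outputs.

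\subsection{Definition}
Let $Q_m(X)=\prod_{l=1}^m(X-x_l)$. For $g\in\C[X]$ of degree less than $N-m$ in $X$, write
\[
Q_m(X)g(X)=\sum_{i=1}^N i\,h_iX^{i-1},\qquad D_g=\sum_{i=1}^Nh_i\frac{\partial}{\partial b_i}.
\]
The $h_i$ are symmetric polynomials in $x_1,\dots,x_m$, and $D_g(P')=Q_mg$. The operator $D_g$ acts on each $E^e(B,B')$. On $E^0$ it satisfies the Leibniz rule for compositions.

\begin{lemma}\label{lemma-descends}
$D_g$ commutes with $\iota_W$. Hence it acts on the morphism spaces of $\cQ_m$.
\end{lemma}

\begin{proof}
We have $[D_g,\iota_W]=\iota_u$, where $u=\sum_ih_i\sum_l(x_l^i-y_l^i)$. Regard $u$ as a polynomial in $e_1(y),\dots,e_m(y)$ with coefficients in $R$. Both $u$ and $\partial u/\partial y_l=-Q_m(y_l)g(y_l)$ vanish at $y=x$. The Jacobian determinant of the elementary symmetric polynomials is non-zero. So the derivatives of $u$ with respect to the $e_k(y)$ also vanish at $y=x$. By Taylor's formula $u\in\fI^2$, and \eqref{eq-I2} applies.
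\end{proof}

\begin{definition}
For a bounded complex $(C,d)$ over $\cQ_m$, let $\delta_C(g)=D_g(d):C\to C[1]$.
\end{definition}

Applying $D_g$ to $d^2=0$ shows that $\delta_C(g)$ is a chain map. Applying it to $df=fd$ shows that $\delta(g)$ commutes with every chain map $f$ up to homotopy. So $\delta(g)$ is a natural transformation on $K^b(\cQ_m)$. For an $m$-tangle $T$, we write $\delta_T(g)$ for its value on $C_P(T)$.

\subsection{Products, added strands and closures}

\begin{lemma}\label{lemma-easy}
\begin{enumerate}
\item $\delta_\beta(g)=0$ for every braid $\beta$.
\item $\delta_{C\otimes C'}(g)=\delta_C(g)\otimes1+1\otimes\delta_{C'}(g)$.
\item $\delta_{IC}(g)=I\delta_C(Xg)-x_m\,I\delta_C(g)$ for $C\in K^b(\cQ_{m-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The differential of $F(\beta)$ does not involve the $b_i$. This gives (1). Symmetric polynomials act in the same way on the two sides of a Soergel bimodule. So $D_g$ satisfies the Leibniz rule for tensor products, which gives (2). Since $Q_m=Q_{m-1}\cdot(X-x_m)$, every morphism $\psi$ of $\cQ_{m-1}$ satisfies
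\begin{equation}\label{eq-D-I}
D_g(I\psi)=I(D_{Xg}\psi)-x_m\,I(D_g\psi).
\end{equation}
This gives (3).
\end{proof}

\begin{lemma}\label{lemma-trace}
For $C\in K^b(\cQ_m)$, we have $\Tr\,\delta_C(g)\simeq\delta_{\Tr C}(Xg)-x_m\,\delta_{\Tr C}(g)$.
\end{lemma}

\begin{proof}
Identify $\Tr\, C$ with a complex $(C',d')$ over $\cQ_{m-1}$. For $G\in\cQ_{m-1}$ and $\varphi\in\Hom(G,C')$, set
\[
\vartheta(\varphi)=\Psi^{-1}D_g\Psi(\varphi)-D_{Xg}(\varphi)+x_m\circ D_g(\varphi).
\]
For a morphism $\psi$ with target $G$, we have $\Psi(\varphi\psi)=\Psi(\varphi)\circ I\psi$. Expand $\vartheta(\varphi\psi)$ by the Leibniz rule. The terms in which $\psi$ is differentiated cancel by \eqref{eq-D-I}. So $\vartheta(\varphi\psi)=\vartheta(\varphi)\psi$. By Yoneda's lemma, $\vartheta$ is the composition with an endomorphism $h$ of $C'$ of homological degree $0$. Next, $\Psi(d'\varphi)=d\,\Psi(\varphi)$, and $x_m$ commutes with $d'$. So
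\[
(hd'-d'h)\varphi=\vartheta(d'\varphi)-d'\vartheta(\varphi)=\big(\Tr\,D_g(d)-D_{Xg}(d')+x_mD_g(d')\big)\varphi.
\]
Thus $h$ is the required homotopy.
\end{proof}

\subsection{Braiding the endpoints}
A pure braid $\tau$ on the $2m$ endpoints may have crossings between oppositely oriented strands. We handle it without computing its complex, by an argument modeled on the derived invariance of Hochschild cohomology \cite{Rickard}.

\begin{lemma}\label{lemma-twist}
For $C\in K^b(\cQ_m)$, we have $\delta_{\Theta_\tau C}(g)\simeq\Theta_\tau\,\delta_C(g)$.
\end{lemma}

\begin{proof}
We may assume that $g=X^k$. Let $\Lambda=\End_{\cQ_m}(\mathbf{B})$, and let $\mathcal{Z}\subset\Lambda$ be the central subalgebra generated by $A$ and $x_1,\dots,x_m$. Then $D=D_g$ is a derivation of $\Lambda$ of degree $2(m+k-N)\leq-2$, and $D(\mathcal{Z})\subset\mathcal{Z}$.

The functor $\Hom(\mathbf{B},-)$ identifies $\cQ_m$ with the category of finitely generated graded projective right $\Lambda$-modules. By Lemma \ref{lemma-all-graphs}, attaching any resolution of $\tau$ is an endofunctor of $\cQ_m$. So $\Theta_\tau=-\otimes_\Lambda Y$, where $Y=\Hom(\mathbf{B},\Theta_\tau\mathbf{B})$ is a bounded complex of bimodules that are projective as right modules. Let $Y'$ be the complex associated to $\tau^{-1}$. The homotopy equivalences of Reidemeister moves are local, and so are natural in the object to which the braids are attached. Therefore $Y'\otimes_\Lambda Y\simeq\Lambda\simeq Y\otimes_\Lambda Y'$ as complexes of bimodules.

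For $z\in\mathcal{Z}$, let $\ad(z)$ be the endomorphism $v\mapsto vz-zv$ of a bimodule. Since $\tau$ is pure, the left and right actions of $x_i$ on $Y$ come from variables on the same strand. The two actions of $A$ are equal. Hence
\begin{equation}\label{eq-ad}
\ad(z)\simeq0\text{ on } Y \text{ and on } Y',\text{ by homotopies of bimodules, for all } z\in\mathcal{Z}.
\end{equation}

For a homogeneous derivation $D''$ of $\Lambda$, let $\Lambda_{D''}$ be $\Lambda[\ve]/(\ve^2)$ with the usual left action and with the right action through $\lambda\mapsto\lambda+\ve D''(\lambda)$. It is an extension of the bimodule $\Lambda$ by a shift of $\Lambda$, and every such extension has this form. On $\Lambda_{D''}$, the map $\ad(z)$ sends $1$ to $\ve D''(z)$. For a complex $(C,d)$ of projective modules, the connecting morphism of $0\to C\to C\otimes_\Lambda\Lambda_{D}\to C\to0$ is $\delta_C(g)$, up to a universal sign.

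Consider the short exact sequence of complexes of bimodules
\begin{equation}\label{eq-ses}
0\to Y'\otimes_\Lambda Y\xrightarrow{\ \ve\ } Y'\otimes_\Lambda\Lambda_D\otimes_\Lambda Y\to Y'\otimes_\Lambda Y\to0.
\end{equation}
All three complexes have homology only in degree $0$. So \eqref{eq-ses} is quasi-isomorphic to an extension $0\to\Lambda\to\Lambda_{D'}\to\Lambda\to0$, where $D'$ is a derivation of the same degree as $D$.

We claim that $D'=D$. On the middle term of \eqref{eq-ses}, $\ad(z)$ is the sum of the maps $\ad(z)$ on the three factors. By \eqref{eq-ad}, only the middle factor contributes on homology. It contributes $\ve$ times the multiplication by $D(z)$ between $Y'$ and $Y$. By \eqref{eq-ad} again, this multiplication is homotopic to the right multiplication by $D(z)$. So $D'(z)=D(z)$ for $z\in\mathcal{Z}$. By (S2), $\Lambda$ is non-negatively graded and is generated by $\mathcal{Z}$ and elements of degree at most $1$. Both derivations vanish on the latter elements for degree reasons. This proves the claim.

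Now apply $C_1\otimes_\Lambda-$ to \eqref{eq-ses}, where $C_1\in K^b(\cQ_m)$, and put $C=C_1\otimes_\Lambda Y'$. The connecting morphism is $\Theta_\tau\delta_C(g)$. By the claim, it corresponds to $\delta_{C_1}(g)$ under the equivalence $\Theta_\tau C\simeq C_1$. By naturality, it is therefore $\delta_{\Theta_\tau C}(g)$. Every complex is homotopy equivalent to such a $C$.
\end{proof}

\subsection{The relations on a knot}
Define $c_j=P^{(j+1)}(x)/j!\in A[x]$, so that $P'(X)=\sum_{j}c_j(X-x)^j$. Then $c_N=N+1$, $c_j=0$ for $j>N$, and
\[
A[x]=\C[x,c_0,\dots,c_{N-1}],\qquad \tA=\C[x,c_1,\dots,c_{N-1}].
\]

\begin{proposition}\label{prop-relation}
Suppose $\omega(K)\leq j\leq N-1$. Write the differential $d$ of $\sC_N(K)$ as a matrix over $\tA$. Then the chain map $\partial d/\partial c_j$ is null-homotopic.
\end{proposition}

\begin{proof}
Fix a construction of $K$ involving only $m$-tangles with $m\leq j$, and let $T_0$ be the final $1$-tangle. Each $m$-tangle $T$ in the construction is a part of the diagram $T_0$. So $\delta_T(X^k)$ induces a morphism $C_P(T_0)\to C_P(T_0)[1]$ for $0\leq k\leq j-m$. Define
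\[
\Xi_T=\sum_{k=0}^{j-m}\binom{j-m}{k}(-x)^{j-m-k}\,\delta_T(X^k):C_P(T_0)\to C_P(T_0)[1].
\]
In other words, $\Xi_T=\delta_T((X-x)^{j-m})$, with $\delta_T$ extended linearly over $\C[x]$. Since $K$ is a knot, the multiplication by any variable of $T_0$ is homotopic to the multiplication by $x$. Lemmas \ref{lemma-easy}, \ref{lemma-trace} and \ref{lemma-twist} therefore give
\[
\Xi_\beta\simeq0,\quad\Xi_{T_1T_2}\simeq\Xi_{T_1}+\Xi_{T_2},\quad\Xi_{IT}\simeq\Xi_T,\quad\Xi_{\Tr T}\simeq\Xi_T,\quad\Xi_{\Theta_\tau T}\simeq\Xi_T
\]
at the respective steps of the construction. By induction, $\Xi_{T_0}\simeq0$. For $m=1$, the derivation $D_{(X-x)^{j-1}}$ annihilates $x$ and sends $P'$ to $(X-x)^j$. So it is $\partial/\partial c_j$, and $\Xi_{T_0}=\partial d/\partial c_j$.
\end{proof}

\section{Dependence on the Potential}\label{sec-jet}

\subsection{One complex for all $N$}\label{subsec-universal}
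The next lemma is an equivariant form of Rasmussen's spectral sequences \cite{Ras}.

Let $K$ be the closure of an $m$-braid $\beta$, and write $x=x_1$ and $\ell=\ell(\beta)$. We compute $\Ext^\ast_{R^e}(R,B)$ by the Koszul complex $B\otimes\bigwedge^\ast(\theta_1,\dots,\theta_m)$ with differential $\sum_i(x_i-y_i)\theta_i$. If $u=\sum_ig_i(x_i-y_i)\in\fI$, then $\iota_u=\sum_ig_i\,\partial/\partial\theta_i$. For $j\geq0$, put
\[
u_j=\frac1{j+1}\sum_{i=1}^m\big((x_i-x)^{j+1}-(y_i-x)^{j+1}\big),\qquad\iota_j=\iota_{u_j}.
\]
Then $W=\sum_jc_ju_j$. Apply $\Ext^\ast_{R^e}(R,-)$ to each term of $F(\beta)$, and denote the induced differential by $d_\chi$. With the usual signs, $d_\chi$ and the $\iota_j$ anti-commute.

The bimodules $B_i$, the maps in $F(\beta)$ and the polynomials $u_j$ are all defined over the subrings generated by differences of variables. Hence
\begin{equation}\label{eq-V}
\Ext^\ast_{R^e}(R,F(\beta))=V\otimes\C[x]
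\end{equation}
for a subspace $V$ preserved by $d_\chi$ and all $\iota_j$. The multiplication by $\theta_1$ satisfies $\iota_0\theta_1+\theta_1\iota_0=1$. So $V=\overline V\oplus\theta_1\overline V$, where $\overline V=\ker\iota_0$. The homology of \eqref{eq-V} is the unreduced HOMFLY-PT homology, and $H(\overline V,d_\chi)$ is the reduced homology $\oH(K)$, which is finite dimensional \cite{Kh,Ras}. We give an element of $\Ext^e(R,F(\beta)^h)$ of internal degree $q$ the degree
\[
(i,\alpha,\kappa)=(h-e,\ 2e+\ell,\ q+2e-\ell).
\]
Then $\iota_j$ has degree $(1,-2,2j)$.

\begin{lemma}\label{lemma-universal}
Regard $c_1,c_2,\dots$ as independent variables. There is a differential $d$ of degree $(1,0,0)$ on $U=\oH(K)\otimes\C[c_1,c_2,\dots]$ with the following properties.
\begin{enumerate}
\item $d$ involves only finitely many $c_j$, and $d=\sum_jc_jd_j+(\text{terms of order at least } 2 \text{ in the } c_j)$, where $d_j$ is induced by $\iota_j$.
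\item For every $N\geq1$, the substitution $c_j\mapsto P^{(j+1)}(x)/j!$ gives $U\otimes\tA\simeq\sC_N(\beta)\{(N-1)\ell\}$, with polynomial grading $\kappa+N\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion of $(\overline V,d_\chi)$ into $(V[c_0],d_\chi+c_0\iota_0)$ is a quasi-isomorphism. Choose a deformation retraction of the latter complex onto $\oH(K)$ that is homogeneous for all three gradings. Apply the homological perturbation lemma to the perturbation $\sum_{j\geq1}c_j\iota_j$. Each $\iota_j$ lowers $\alpha$, the homotopy preserves $\alpha$, and $\alpha$ is bounded below on $V[c_0]$. So the perturbation series terminate on each element, whatever values are substituted for finitely many $c_j$ with the others set to zero. The result is a differential $d=\sum_\mu c^\mu d_\mu$, where $c^\mu$ runs over the non-constant monomials, and the coefficient of $c_j$ is $d_j$. The map $d_\mu$ has degree $(1,-2\sum\mu_j,2\sum j\mu_j)$. Since $\oH(K)$ is finite dimensional, almost all $d_\mu$ vanish. This proves (1).

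Fix $N$, and regard $\tA$ as the subring $\C[x,c_1,\dots,c_{N-1}]$ of $A[x]$. By the above, $U\otimes\tA$ is homotopy equivalent to
\[
\Big(V[c_0]\otimes\tA,\ d_\chi+\sum_{j=0}^Nc_j\iota_j\Big)=\big(E^\ast(R,F(\beta)),\ d_\chi+\iota_W\big).
\]
By Lemma \ref{lemma-acyclic}, the projection from this complex to $\sC_N(\beta)$ is a quasi-isomorphism. Both are bounded complexes of free $\tA$-modules, so it is a homotopy equivalence. For $e=0$, we have $\kappa+N\alpha=q+(N-1)\ell$. This proves (2).
\end{proof}

\subsection{Removing variables}\label{subsec-jet}

\begin{proof}[Proof of Theorem \ref{thm-jet}]
Choose $N>n$ so large that the differential $d$ of $U$ involves only $c_1,\dots,c_{N-1}$. Let $n\leq j<N$. By Proposition \ref{prop-relation}, Lemma \ref{lemma-universal} and naturality, there is a matrix $h$ over $\tA$ with
\[
\partial d/\partial c_j=hd-dh.
\]
After setting $x=0$ and taking a homogeneous component, we may assume that $h$ is an endomorphism of $U$ of degree $-\deg c_j$.

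Solve $\partial G/\partial c_j=hG$, $G|_{c_j=0}=1$ in power series of $c_j$. The solution $G$ is homogeneous of degree $0$. Every variable has $\alpha$-degree $2$, and $\oH(K)$ is finite dimensional. So $G$ is a polynomial and $G-1$ is nilpotent. Moreover,
\[
\frac{\partial}{\partial c_j}(G^{-1}dG)=G^{-1}\Big(\frac{\partial d}{\partial c_j}-hd+dh\Big)G=0.
\]
Thus $G^{-1}dG=d|_{c_j=0}$. The null-homotopies of the other derivatives of $d$ restrict to $c_j=0$, so we can repeat this step. In the end, $d$ is conjugate to its restriction to $c_n=c_{n+1}=\cdots=0$. Take this restriction as the differential of $U(K)$. The theorem follows from Lemma \ref{lemma-universal} and \eqref{eq-braid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
Let $U'=U/(c_2,c_3,\dots)$, a complex over $\C[c_1]$. If $N\geq\max\{2,\omega(K)\}$, then Theorem \ref{thm-jet} gives $\sC_N(K)\otimes_{\tA}\C[a]\simeq U'$, with $c_1=2a$. Let $(i,\alpha,\kappa)$ be the degree of the generator of $H(U')$ modulo torsion. Then $(2N-2)s_N(K)=\kappa+N\alpha$.

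The torsion of $H(U')$ is annihilated by a power of $c_1$. So this generator maps to a generator of the homology of $U'/(c_1-2)$. By Lemma \ref{lemma-universal} for $N=1$, that complex, graded by $\kappa+\alpha$, is homotopy equivalent to $\sC_1(\beta)/(x)=\C$. Hence $\kappa+\alpha=0$ and $s_N(K)=\alpha/2$.
\end{proof}

\subsection{Bounds on the tangle width}\label{subsec-width}

\begin{proof}[Proof of Lemma \ref{lemma-width}]
View $m$-tangles as tangles in a ball. The mapping class group of the boundary sphere with its $2m$ marked points is generated by half twists. So an orientation preserving homeomorphism of the ball that takes inputs to inputs and outputs to outputs changes a tangle by an operation $\Theta_\tau$ and products with braids. We may therefore reparametrize the ball freely. The following moves are then available.
\begin{itemize}
\item[(a)] Join an input to an output along any arc in the boundary sphere. This is $\Tr$.
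\item[(b)] Glue an $m_1$-tangle to an $m_2$-tangle along a disc containing $t$ endpoints, where $t=0$ or $1$. To do so, add trivial strands on the right of one and on the left of the other, and take the product of the two resulting $(m_1+m_2-t)$-tangles. Adding strands on the left differs from adding them on the right by products with braids.
\end{itemize}

Rational tangles are reparametrizations of the trivial $2$-braid. Gluing two $2$-tangles along a disc containing two endpoints is move (b) with $t=1$ followed by move (a). It involves only $2$-tangles and $3$-tangles. If $K$ is a union of two arborescent tangles, we glue them in this way and apply (a) once more. So $\omega(K)\leq3$.

Now let $G$ be the graph of a diagram of tree-width at most $k$. If $G$ has a loop or a cut vertex, then smoothing the corresponding nugatory crossing expresses $K$ as a connected sum of knots with smaller diagrams, again of tree-width at most $k$. A connected sum is a product of $1$-tangles. So, by induction, we may assume that $G$ is $2$-connected and loopless.

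Since $G$ is $4$-valent, its carving-width is at most $4k+4$ \cite{Bienstock}; see also \cite{DPSS}. That is, its vertex set can be split in two recursively, down to single vertices, so that at most $4k+4$ edges leave each part. By \cite[(5.1)]{ST}, we can arrange that every proper part and its complement both induce connected subgraphs. Then each proper part is the set of crossings of a tangle in a disc with at most $2k+2$ inputs. This tangle arises from the tangles of its two halves by placing them side by side and joining endpoints without new crossings. This is move (b) with $t=0$, followed by moves (a), and it involves at most $4k+4$ inputs. The whole diagram, cut open along one edge, arises from its two halves in the same way.
\end{proof}

\section{Twisted Torus Knots}\label{sec-examples}

We compute $s_N(K_n)$ by deciding whether the slice-Bennequin inequality for the braid \eqref{def-K-n} is an equality. The argument compares two morphisms from $R$ to shifts of $F(\sigma_1^2)$, which are the eigenmaps of Elias and Hogancamp \cite{EH}. The choice of braids was suggested by the flag Hilbert scheme picture of \cite{GNR}, on which the proof does not depend. Hubbard and Lee studied Plamenevskaya's invariant for similar braids \cite{HL}.

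\subsection{A criterion}
Let $\beta$ be an $m$-braid word whose closure is a knot $K$, and let $\overline{\sC}_N(\beta)=\sC_N(\beta)\otimes_{\tA}\C[a]$. Among the Bott-Samelson bimodules that make up $F(\beta)$, exactly one is trivial. It is the copy of $R$ given by the oriented resolution. Projecting onto it and setting all $x_i$ to $0$ defines a map $\epsilon:\overline{\sC}_N(\beta)\to\C[a]$ of degree $0$. This is a chain map, since every composition $R\to B_i\to R$ is divisible by $x_i-x_{i+1}$.

\begin{lemma}\label{lemma-criterion}
$s_N(K)-\ell(\beta)/2$ is a non-negative integer. It is zero if and only if $\overline{\sC}_N(\beta)$ has a cycle $f$ of homological and polynomial degree $0$ with $\epsilon(f)=1$.
\end{lemma}

\begin{proof}
We first show that $\epsilon$ is non-zero on homology, using the generator of Gornik \cite{Gornik}. Consider $\psi=\prod_{i\geq2}(P'(x_i)/x_i)$ in the oriented resolution. It is annihilated by every $x_i$, and $\epsilon(\psi)=(2a)^{m-1}$. The module $\Hom_{\cQ_m}(R,B_i)$ is annihilated by $(P'(x_i)-P'(x_{i+1}))/(x_i-x_{i+1})$, which is, up to sign, an entry of the Koszul factorization of the closed graph. This polynomial acts on $\psi$ as $2a$. So $a\psi$ is a cycle, and $\epsilon(a\psi)\neq0$.

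Hence $\epsilon$ sends a homogeneous generator of the homology modulo torsion to a non-zero multiple of $a^t$ for some $t\geq0$. The generator then has degree $(2N-2)t$. By \eqref{eq-braid}, $s_N(K)=\ell(\beta)/2+t$.
\end{proof}

Since $K$ is a knot, $\ell(\beta)$ is even. So $s_N(K)$ is an integer.

\subsection{Unital morphisms}
From now on, braids have $n$ strands and $p=\binom n2$. Let $\mathcal{N}\subset K^b(\cS_n)$ be the thick subcategory generated by shifts of non-trivial Bott-Samelson bimodules. It is closed under tensoring with any complex on either side. Call a morphism $F(\beta)\to F(\beta')$ of degree $0$ \emph{unital} if its cone is in $\mathcal{N}$. Isomorphisms are unital, and so are compositions and tensor products of unital morphisms.

For a positive braid $\gamma$, the term of $F(\gamma)$ in degree $0$ is $R$. Its inclusion $\eta_\gamma:R\to F(\gamma)$ is unital and spans the space of morphisms of degree $0$. Since $F(\beta)$ is invertible, it follows that
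\begin{equation}\label{eq-unique}
\text{every morphism } F(\beta)\to F(\beta\gamma)\text{ of degree } 0\text{ is a multiple of } 1\otimes\eta_\gamma.
\end{equation}

As a complex of bimodules, $F(\sigma_1)$ has homology only in degree $-1$, where it is a shift of $R$ with one action twisted by the transposition. So $F(\sigma_1^2)$ has homology only in its lowest degree $-2$, where it is a shift of $R$. The inclusion of cycles is a homogeneous quasi-isomorphism
\[
\rho:R\to F(\sigma_1^2)[-2].
\]
Soergel bimodules are free on each side, so tensor products of quasi-isomorphisms are quasi-isomorphisms.

\begin{lemma}\label{lemma-nonzero}
In $K^b(\cS_n)$, a morphism with source $R$ that is a composition of shifts of unital morphisms and of quasi-isomorphisms is non-zero. Unital morphisms are non-zero.
\end{lemma}

\begin{proof}
Let $u=\sum_i(x_i^2-y_i^2)\in\fI$. Let $\mathcal{D}$ be the singularity category of $R^e/(u)$, that is, the bounded derived category of finitely generated modules modulo the perfect complexes. There is an evident triangulated functor $K^b(\cS_n)\to\mathcal{D}$, which inverts quasi-isomorphisms.

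A Bott-Samelson bimodule $B$ is the quotient of a polynomial ring $S'$ over $R^e$ by a homogeneous regular sequence. This sequence consists of linear forms and one quadratic form $x'x''-y'y''$ for each wide edge. Modulo the linear forms, $u$ is $-2$ times the sum of the quadratic forms. If $B$ is non-trivial, we can thus replace one quadratic form by $u$. The Koszul complex of the remaining elements is then a finite free resolution of $B$ over $S'/(u)$, and so over $R^e/(u)$. Therefore $\mathcal{N}$ maps to zero in $\mathcal{D}$, and unital morphisms become isomorphisms.

On the other hand, $u=\sum_i(x_i+y_i)(x_i-y_i)$. So Tate's resolution \cite{Tate} of $R$ over $R^e/(u)$ is minimal and infinite, and $R\neq0$ in $\mathcal{D}$. This proves the first statement. It also shows that $R\notin\mathcal{N}$. Hence no invertible complex is in $\mathcal{N}$, which proves the second.
\end{proof}

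\subsection{Large $N$}
Write $\gamma_0=(\sigma_1\cdots\sigma_{n-1})^r$ and $\beta=\sigma_1^{-2M}\gamma_0$. Then $\ell(\beta)/2=(r-1)(n-1)/2-M$.

\begin{lemma}\label{lemma-large}
$s_N(K_n)=\ell(\beta)/2+1$ for $N\geq n$.
\end{lemma}

\begin{proof}
Deleting $(r-1)(n-1)$ crossings from $\beta$ gives a cobordism from $K_n$ to the $(2,1-2M)$ torus knot, for which $s_N=1-M$. So $s_N(K_n)\leq\ell(\beta)/2+1$. Since $\omega(K_n)\leq n$, Theorem \ref{thm-stable} and Lemma \ref{lemma-criterion} reduce the lemma to the following claim: for large $N$, there is no cycle $f$ of degree $0$ in $\overline{\sC}_N(\beta)$ with $\epsilon(f)=1$.

The internal degrees of $\Ext^\ast_{R^e}(R,F(\beta))$ are bounded below independently of $N$, while $a$ and $\iota_W$ have degrees $2N-2$ and $2N+2$. So, for large $N$, the complexes $\overline{\sC}_N(\beta)$ and $\Hom_{R^e}(R,F(\beta))/(x)$ agree in polynomial degree $0$. By \eqref{eq-V}, such an $f$ lifts to a chain map of bimodules $f:R\to F(\beta)$ whose component in the oriented resolution is the identity. Gaussian elimination of this component shows that $f$ is unital. By Lemma \ref{lemma-nonzero}, the composition
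\[
R\xrightarrow{\ f\ }F(\beta)\xrightarrow{\rho^{\otimes M}\otimes1}F(\sigma_1^{2M}\beta)[-2M]\simeq F(\gamma_0)[-2M]
\]
is non-zero. But $F(\gamma_0)$ vanishes in degree $-2M$, because $2M>r(n-1)$. This is a contradiction.
\end{proof}

\subsection{Small $N$}
The braid $\sigma_1^{-2}\Delta^2$ is positive, $\Delta^2$ is central, and $\gamma_0=\Delta^{2p}\sigma_1\cdots\sigma_{n-1}$. So $\gamma=\sigma_1^{-2p}\gamma_0$ is a positive braid.

\begin{lemma}\label{lemma-nilpotent}
If $N<n$, then $\rho^{\otimes p}\otimes\eta_\gamma=0$ in $K^b(\cQ_n)$.
\end{lemma}

\begin{proof}
The ideal $\fI$ is generated by the regular sequence $\sum_i(x_i^k-y_i^k)$, $1\leq k\leq n$. Since $N+1\leq n$, one of these generators has coefficient $1$ in $W$. Computing with the Koszul resolution of $B_{\mathrm{top}}$, we see that the identity of $B_{\mathrm{top}}$ lies in $\iota_WE^1$. So $B_{\mathrm{top}}=0$ in $\cQ_n$. By (S4),
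\begin{equation}\label{eq-vanish}
\text{every morphism } R\to F(\Delta^2)[-2p]\text{ is zero in } K^b(\cQ_n).
\end{equation}

We now work in $K^b(\cS_n)$. Let $e:F(\sigma_1^2)\to F(\Delta^2)$ be the unital morphism in \eqref{eq-unique}, and let $\zeta=e\circ\rho$. For $1\leq i<j\leq n$, let $\xi=(\sigma_{i-1}\cdots\sigma_1)(\sigma_{j-1}\cdots\sigma_2)$. Then $A_{ij}=\xi\sigma_1^2\xi^{-1}$ is the standard generator of the pure braid group, and $\Delta^2$ is the product of the $p$ braids $A_{ij}$ in a suitable order. We claim that $\zeta$ factors through $F(A_{ij})[-2]$.

Fix an isomorphism $\varphi:F(A_{ij})\otimes F(\xi)\to F(\xi)\otimes F(\sigma_1^2)$. Since $-\otimes F(\xi)$ is an equivalence, there is a morphism $\rho_{ij}:R\to F(A_{ij})[-2]$ with $\varphi\circ(\rho_{ij}\otimes1)=1\otimes\rho$. Precomposing with $\eta_\xi$, we get
\[
\varphi\circ(1\otimes\eta_\xi)\circ\rho_{ij}=(\eta_\xi\otimes1)\circ\rho.
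\]
The braid $\xi\sigma_1^2$ is the product of the two positive permutation braids $\xi\sigma_1$ and $\sigma_1$. So it is a left divisor of $\Delta^2$ in the positive braid monoid, and there is a unital morphism $e':F(\xi\sigma_1^2)\to F(\Delta^2)$. By \eqref{eq-unique} and Lemma \ref{lemma-nonzero}, $e'\circ(\eta_\xi\otimes1)$ is a non-zero multiple of $e$. Composing the last display with $e'$ proves the claim.

By the claim, $\zeta^{\otimes p}=e^{\otimes p}\circ\rho^{\otimes p}$ factors through $F(\Delta^2)[-2p]$. By \eqref{eq-vanish}, it is zero in $K^b(\cQ_n)$. The unital morphism $e^{\otimes p}:F(\sigma_1^{2p})\to F(\Delta^{2p})$ is a non-zero multiple of the morphism in \eqref{eq-unique}. So $1\otimes\eta_\gamma$ factors through $e^{\otimes p}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-jump}]
By Lemma \ref{lemma-large}, it remains to show that $s_N(K_n)=\ell(\beta)/2$ for $2\leq N<n$. Represent $\beta$ by the word $\sigma_1^{-l}\gamma$, where $l=2M-2p>0$ and $\gamma$ is written as a positive word.

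Complete $\rho^{\otimes p}$ to a distinguished triangle $Z\to R\to F(\sigma_1^{2p})[-2p]$. Since $B_1\otimes_RB_1\cong B_1\oplus B_1\{2\}$, the complex $B_1\otimes Z$ is a bounded exact complex of free modules over the ring $B_1$. So it is contractible. Let $\eta':F(\sigma_1^{-l})\to R$ be the projection onto the term of degree $0$. Its cone is homotopy equivalent to a complex of sums of shifts of $B_1$. Hence the left vertical arrow in the following commutative square is a homotopy equivalence.
\[
\begin{array}{ccc}
F(\sigma_1^{-l})\otimes Z\otimes F(\gamma)&\longrightarrow&F(\sigma_1^{-l})\otimes F(\gamma)\\[2pt]
\big\downarrow{\scriptstyle\eta'\otimes1\otimes1}&&\big\downarrow{\scriptstyle\eta'\otimes1}\\[2pt]
Z\otimes F(\gamma)&\longrightarrow&F(\gamma)
\end{array}
\]
Pass to $K^b(\cQ_n)$. By Lemma \ref{lemma-nilpotent}, $\eta_\gamma:R\to F(\gamma)$ lifts to the lower left corner, and therefore to the upper left corner. This gives a morphism $f:R\to F(\beta)$ of degree $0$ with $(\eta'\otimes1)f\simeq\eta_\gamma$. The map $\eta'\otimes1$ is the identity on the oriented resolution. So the image of $f$ in $\overline{\sC}_N(\beta)$ is a cycle with $\epsilon(f)=\epsilon(\eta_\gamma)=1$. Now apply Lemma \ref{lemma-criterion}.
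\end{proof}

\section{The Exterior Algebra Action}\label{sec-action}

For a bounded complex $(C,d)$ of finitely generated free $A$-modules, $\partial d/\partial b_i$ induces an operator $\delta_i$ on $H(C\otimes_A\C)$, which is natural in $C$. It is the connecting homomorphism for the coefficient sequence $0\to\C\to\C[b_i]/(b_i^2)\to\C\to0$. So, for $C=\sC_N(K)$, it is Wu's operator \cite[Subsection 5.1]{Wu}.

\subsection{Vanishing}

\begin{proof}[Proof of Part (1) of Theorem \ref{thm-action}]
Let $C=\sC_N(K)$. The ring $\tA$ is free over both $\C[c_1,\dots,c_{n-1}]$ and $A$. By Theorem \ref{thm-jet} and Hilbert's syzygy theorem, $H(C)$ has projective dimension at most $n-1$ over $A$. Fix a homological degree $i$ and consider the canonical truncations of $C$. The bound on the projective dimension gives $H^i((\tau_{\geq i+n}C)\otimes^L_A\C)=0$. So every class in $H^i(C\otimes_A\C)$ comes from $(\tau_{<i+n}C)\otimes^L_A\C$. This complex has no homology in degree $i+n$. By naturality, every product of $n$ operators annihilates the class.
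\end{proof}

\subsection{Non-vanishing}
Let $K$ be the closure of $\Delta^2\gamma$, where $\gamma$ is now any positive $n$-braid for which $K$ is a knot. Then $\omega(K)\leq n$, and $U(K)$ is a complex over $\C[c_1,\dots,c_{n-1}]$.

\begin{lemma}\label{lemma-summand}
Up to shift and homotopy, the Koszul complex $\mathsf{K}$ of $c_1,\dots,c_{n-1}$ is a direct summand of $U(K)$.
\end{lemma}

\begin{proof}
We first show that $d_{n-1}\cdots d_1\neq0$ on $\oH(K)$. The polynomials $u_0,\dots,u_{n-1}$ form a regular sequence generating $\fI$. Write $u_j=\sum_ig_{ji}(x_i-y_i)$, and let $\mathfrak{d}=(x_1-y_1,\dots,x_n-y_n)$. For $B\in\cS_n$, the natural map
\[
\nu=\iota_{n-1}\cdots\iota_1\iota_0:\ \Ext^n_{R^e}(R,B)=B/\mathfrak{d}B\longrightarrow\Hom_{R^e}(R,B)=\{b\in B\mid\mathfrak{d}b=0\}
\]
is the multiplication by $\pm\det(g_{ji})$. For these nested regular sequences, $\fI:\mathfrak{d}=\fI+(\det(g_{ji}))$ and $\fI:\det(g_{ji})=\mathfrak{d}$ \cite[Section 2.3]{BH}. So $\nu$ is an isomorphism for $B=B_{\mathrm{top}}$.

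By (S1) and (S4), $F(\Delta^2)$ is homotopy equivalent to a complex in degrees $\geq-2p$ whose terms in degrees $-2p$ and $1-2p$ are sums of shifts of $B_{\mathrm{top}}$. So $\nu$ is an isomorphism on cycles in degree $-2p$. As with $F(\sigma_1^2)$, the homology of $F(\Delta^2)$ is a shift of $R$ in its lowest degree, which gives a quasi-isomorphism $\rho_\Delta:R\to F(\Delta^2)[-2p]$. Its class is thus in the image of $\nu$ on homology. By naturality, so is the class of $(1\otimes\eta_\gamma)\rho_\Delta$. The latter class is non-zero by Lemma \ref{lemma-nonzero}. Since the image of $\iota_0$ is $\overline V\otimes\C[x]$, we conclude that $d_{n-1}\cdots d_1v\neq0$ for some homogeneous $v\in\oH(K)$.

The dual of $\mathsf{K}$ is a resolution of $\C$. So evaluation at the generator of top exterior degree is a quasi-isomorphism from $\Hom(\mathsf{K},U(K))$ to $U(K)/(c_1,\dots,c_{n-1})=\oH(K)$, up to shift. Choose a chain map $f:\mathsf{K}\to U(K)$ corresponding to $v$. Its reduction modulo $(c_1,\dots,c_{n-1})$ intertwines the linear terms of the differentials, so it sends $1\in\mathsf{K}$ to $\pm d_{n-1}\cdots d_1v$. Choose a homogeneous linear form on $\oH(K)$ taking the value $1$ on this vector. It defines a chain map $U(K)\to\C$ whose composition with $f$ is the quasi-isomorphism $\mathsf{K}\to\C$.
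\end{proof}

\begin{proof}[Proof of Part (2) of Theorem \ref{thm-action}]
By Lemma \ref{lemma-summand}, $\sC_N(K)$ has a summand that is a free $A$-resolution of
\[
A'=A[x]/(c_0,c_1,\dots,c_{n-1})\cong\C[x,c_n,\dots,c_{N-1}].
\]
Set $b_n=\cdots=b_N=0$. The relation $c_{n-1}=0$ becomes $x^{N-n+1}=0$. The relations $c_{n-2}=\cdots=c_0=0$ then give $b_{n-1}=\cdots=b_1=0$. So the quotient is $\C[x]/(x^{N-n+1})$, with all $b_i$ acting by zero. It is finite dimensional, and $A'$ is a polynomial ring in $N-n+1$ variables. Hence $b_n,\dots,b_N$ is a regular sequence on $A'$.

It follows that $\sC_N(K)/(b_n,\dots,b_N)$ has the Koszul complex of $b_1,\dots,b_{n-1}$ as a summand up to homotopy. On this Koszul complex, $\delta_1\cdots\delta_{n-1}\neq0$.

For the last statement of the theorem, take $n=N$ and $\gamma=\sigma_1\cdots\sigma_{N-1}$. Every non-zero ideal of an exterior algebra contains its top exterior power, so the action is faithful.
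\end{proof}

\begin{remark}
Parts (1) and (2) together show that $\omega(K)=n$ for these knots when $n\geq3$. For example, the $(3,4)$ torus knot is arborescent and has tangle width $3$. So the first bound in Lemma \ref{lemma-width} is sharp.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Becker} H. Becker, \emph{Khovanov-Rozansky homology via Cohen-Macaulay approximations and Soergel bimodules}, arXiv:1105.0702.

\bibitem{BGS} A. Beilinson, V. Ginzburg, W. Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. \textbf{9} (1996).

\bibitem{Bienstock} D. Bienstock, \emph{On embedding graphs in trees}, J. Combin. Theory Ser. B \textbf{49} (1990).

\bibitem{BS} F. Bonahon, L. Siebenmann, \emph{New geometric splittings of classical knots and the classification and symmetries of arborescent knots}, preprint.

\bibitem{BF} M. Borodzik, P. Feller, \emph{Up to topological concordance links are strongly quasipositive}, J. Math. Pures Appl. \textbf{132} (2019).

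\bibitem{BH} W. Bruns, J. Herzog, \emph{Cohen-Macaulay rings}, Cambridge University Press, 1993.

\bibitem{CG} A. Chandler, E. Gorsky, \emph{Structures in HOMFLY-PT homology}, Exp. Math. \textbf{33} (2024).

\bibitem{Conway} J. H. Conway, \emph{An enumeration of knots and links, and some of their algebraic properties}, Computational Problems in Abstract Algebra, Pergamon, 1970.

\bibitem{DHST} I. Dai, J. Hom, M. Stoffregen, L. Truong, \emph{More concordance homomorphisms from knot Floer homology}, Geom. Topol. \textbf{25} (2021).

\bibitem{DPSS} A. de Mesmay, J. Purcell, S. Schleimer, E. Sedgwick, \emph{On the tree-width of knot diagrams}, J. Comput. Geom. \textbf{10} (2019).

\bibitem{EH} B. Elias, M. Hogancamp, \emph{Categorical diagonalization}, arXiv:1707.04349.

\bibitem{EW} B. Elias, G. Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. \textbf{180} (2014).

\bibitem{Gornik} B. Gornik, \emph{Note on Khovanov link cohomology}, arXiv:math/0402266.

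\bibitem{GM} E. Gorsky, A. Mellit, \emph{Tautological classes for $(n,n+1)$ torus knots}, arXiv:2601.16877.

\bibitem{GNR} E. Gorsky, A. Negu\c{t}, J. Rasmussen, \emph{Flag Hilbert schemes, colored projectors and Khovanov-Rozansky homology}, Adv. Math. \textbf{378} (2021).

\bibitem{HL} D. Hubbard, C. R. S. Lee, \emph{Stability and triviality of the transverse invariant from Khovanov homology}, Topology Appl. \textbf{275} (2020).

\bibitem{JMZ} A. Juh\'asz, M. Miller, I. Zemke, \emph{Knot cobordisms, bridge index, and torsion in Floer homology}, J. Topol. \textbf{13} (2020).

\bibitem{Kh} M. Khovanov, \emph{Triply-graded link homology and Hochschild homology of Soergel bimodules}, Internat. J. Math. \textbf{18} (2007).

\bibitem{KR1} M. Khovanov, L. Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. \textbf{199} (2008).

\bibitem{KR2} M. Khovanov, L. Rozansky, \emph{Matrix factorizations and link homology II}, Geom. Topol. \textbf{12} (2008).

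\bibitem{Krasner} D. Krasner, \emph{Equivariant $sl(n)$-link homology}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{Lewark} L. Lewark, \emph{Rasmussen's spectral sequences and the $\slmf_N$-concordance invariants}, Adv. Math. \textbf{260} (2014).

\bibitem{LL} L. Lewark, A. Lobb, \emph{New quantum obstructions to sliceness}, Proc. Lond. Math. Soc. \textbf{112} (2016).

\bibitem{NST} Y. Nozaki, K. Sato, M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem{Ras} J. Rasmussen, \emph{Some differentials on Khovanov-Rozansky homology}, Geom. Topol. \textbf{19} (2015).

\bibitem{Rickard} J. Rickard, \emph{Derived equivalences as derived functors}, J. London Math. Soc. \textbf{43} (1991).

\bibitem{Rouquier} R. Rouquier, \emph{Categorification of $\slmf_2$ and braid groups}, Contemp. Math. \textbf{406} (2006).

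\bibitem{ST} P. Seymour, R. Thomas, \emph{Call routing and the ratcatcher}, Combinatorica \textbf{14} (1994).

\bibitem{Soergel90} W. Soergel, \emph{Kategorie $\mathcal{O}$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem{Soergel92} W. Soergel, \emph{The combinatorics of Harish-Chandra bimodules}, J. Reine Angew. Math. \textbf{429} (1992).

\bibitem{Tate} J. Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. \textbf{1} (1957).

\bibitem{Webster} B. Webster, \emph{Khovanov-Rozansky homology via a canopolis formalism}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem{WW} B. Webster, G. Williamson, \emph{A geometric model for Hochschild homology of Soergel bimodules}, Geom. Topol. \textbf{12} (2008).

\bibitem{Wu-equi} H. Wu, \emph{Equivariant colored $\slmf(N)$-homology for links}, J. Knot Theory Ramifications \textbf{21} (2012).

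\bibitem{Wu} H. Wu, \emph{Equivariant Khovanov-Rozansky homology and Lee-Gornik spectral sequence}, Quantum Topol. \textbf{6} (2015), arXiv:1211.6732.

\end{thebibliography}

\end{document}
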